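\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
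\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\ru}{\mathrm u}
\newcommand{\rs}{\mathrm s}

\begin{document}

\title{Kolyvagin's conjecture for modular forms at all odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F11, 11R23, 14C15}
\keywords{Modular forms, Heegner cycles, Kolyvagin's conjecture, anticyclotomic Iwasawa theory}

\begin{abstract}
Let $f$ be a newform of even weight $k\geq 2$ on $\Gamma_0(N)$ and let $K$ be an imaginary quadratic field satisfying the generalized Heegner hypothesis. We prove Kolyvagin's conjecture on the non-vanishing of the derived Heegner classes of $f$ at every odd prime $p$. The prime may be non-ordinary, smaller than $k$, Eisenstein, non-split in $K$ or a divisor of $N$, and $f$ may have complex multiplication. We first treat well-chosen fields $K$, by applying results of Rubin and of Fouquet--Wan on main conjectures to a form congruent to $f$. We then reach every $K$ through level raising and an identity between four toric periods.
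\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By applying derivative operators to Heegner points, Kolyvagin attached a system of cohomology classes to an elliptic curve and an imaginary quadratic field $K$. He conjectured in \cite{Ko} that these classes are not all zero. Zhang \cite{Z} proved this at ordinary primes, under hypotheses on the residual representation. Many more cases in weight $2$ were obtained in \cite{Sw,BCGS,CS,LZ}. In higher weight, Heegner points are replaced by the Heegner cycles of Nekov\'a\v r \cite{N1} and Besser \cite{Bes}, and cases of the conjecture at ordinary primes were proved in \cite{W,LV,LPV}. Da Ronche \cite{DR} treated non-ordinary primes $p>k+1$ that split in $K$. He assumes that the level is square-free and prime to $p$, that the Galois image is large, and several local conditions at $p$ and at the primes dividing the level. The aim of this paper is to remove all of these hypotheses.

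\subsection{Setting}

Let $f=\sum a_n(f)q^n\in S_k(\Gamma_0(N))$ be a newform of even weight $k\geq2$. Let $K$ be an imaginary quadratic field whose discriminant $D_K$ is prime to $N$, and let $N^+$ and $N^-$ be the split and inert parts of $N$. In order to have Heegner cycles we assume that $N^-$ is a square-free product of an even number of primes.

Let $p$ be an odd prime and fix an isomorphism $\overline\Q_p\cong\mathbb C$. Let $E/\Q_p$ be a large finite extension, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We write $(\rho_f,V)$ for the self-dual twist of the Galois representation of $f$, whose determinant is the cyclotomic character $\chi_p$. We fix a stable lattice $T_f\subset V$ and set $A_{f,M}:=T_f/\varpi^MT_f$.

A Kolyvagin integer is a square-free product $c$ of primes $\ell\nmid Np$ inert in $K$ such that
$$M(c):=\min_{\ell\mid c}\ \min\{v_\varpi(a_\ell(f)),v_\varpi(\ell+1)\}>0 .$$
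Let $K_c$ be the ring class field of conductor $c$ and let $y_c\in H^1(K_c,T_f)$ be the Abel--Jacobi image of the Heegner cycle of conductor $c$. Choose generators $\sigma_\ell$ of $(\cO_K/\ell)^\times/\F_\ell^\times$ and set
$$D_c:=\prod_{\ell\mid c}\ \sum_{i=1}^{\ell}i\sigma_\ell^i,\qquad z_c:=\sum_\sigma\sigma D_cy_c,$$
where $\sigma$ runs over lifts of the elements of $\Gal(K_1/K)$. For $M\leq M(c)$, the Kolyvagin class $\kappa_f(M,c)\in H^1(K,A_{f,M})$ is obtained by descending $z_c$ modulo $\varpi^M$ to $K$. If $H^0(K_c,A_{f,M})\neq0$, one first multiplies $z_c$ by a non-zero constant independent of $c$ and $M$. Let $\kappa_f$ be the set of these classes.

\subsection{Main result}

\begin{conjecture}[Kolyvagin]\label{conj}
$\kappa_f\neq\{0\}$.
\end{conjecture}

We prove it in a stronger form, which does not depend on the lattice or on normalizing constants.

\begin{theorem}\label{main}
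Let $p$ be any odd prime. There are integers $s,C\geq0$ with the following property. For every $M\geq C$ there is a Kolyvagin integer $c$, with $s$ prime factors and $M(c)\geq M$, such that $\varpi^{M-C}z_c$ has non-zero image in $H^1(K_c,A_{f,M})$. In particular, $\kappa_f\neq\{0\}$.
\end{theorem}

This settles \cite[Conjecture 1.1]{DR}, which concerns non-ordinary primes $p\nmid 6N$ split in $K$. We do not treat $p=2$. We also make no claim on the classes with $M=1$: these can all vanish when $p$ divides a Tamagawa number (see \cite{BCGS}).

When $\overline\rho_f$ is irreducible we use a divisibility from the preprint \cite{FW} of Fouquet and Wan, stated as Theorem \ref{FW}(2). It comes from the same Eisenstein congruences as the result of Wan used in \cite{DR}. It is not needed when $\overline\rho_f$ is reducible.

\subsection{Strategy of proof}

We work with Sweeting's ultraprimes \cite{Sw} (see also \cite{MZ}), so that Kolyvagin classes have coefficients in $V$ and bounded errors disappear.
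\begin{enumerate}
\item When $Np$ splits in $K$, we prove the Euler system divisibility in the main conjecture for the $p$-adic $L$-function of Bertolini--Darmon--Prasanna, and we show that equality implies Conjecture \ref{conj}. For $p\nmid N$ and large image such a divisibility is due to Kobayashi--Ota \cite{KO}, and in weight $2$ the implication is due to \cite{BCGS,Kim}. We adapt Howard's argument \cite{Ho}, but we interpolate only the Kolyvagin derivatives of the $p$-adic $L$-function and never the Heegner classes. For this reason no condition at $p$ appears.
\item We obtain equality for suitable $K$ by comparing $\lambda$-invariants with those of a congruent form, as in \cite{GV,CGLS}.
\item For a general $K$, let $f^K$ be the quadratic twist of $f$. We choose $K'$ and $K''$ such that the conjecture holds for $(f,K')$ and $(f^K,K'')$, and we raise the level for the three pairs at once. As in \cite{BD,Z,W,Sw}, reciprocity laws reduce the conjecture to the non-vanishing of a toric period of a newform $g$ highly congruent to $f$.
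\item Writing $L(\cdot)$ for the central value, the identity
$$L(g)L(g^K)\cdot L(g^{K'})L(g^{KK''})=L(g)L(g^{K'})\cdot L(g^K)L(g^{KK''})$$
becomes a relation between four toric periods. It bounds the divisibility of the first period. To control the norms occurring in it, we kill an adjoint Selmer group, in the manner of \cite{Ra,Sw}.
\end{enumerate}

\subsection{Structure of the paper}

Section \ref{s2} introduces the Selmer groups. Section \ref{s3} contains the geometry and the level raising, and Section \ref{s4} the properties of Kolyvagin classes. Steps (1) and (2) are carried out in Section \ref{s5}, and steps (3) and (4) in Section \ref{s6}.

\subsection{Notation}
\begin{itemize}
\item $\tau$ is a complex conjugation, $V^\pm$ are its eigenlines and $\pr^\pm:V\to V^\pm\cong E$ are the projections. We write $[\ ,\ ]$ for the determinant pairing on $T_f$ and $\ad$ for the trace zero endomorphisms of $V$.
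\item A superscript $K$ denotes the twist by the quadratic character $\epsilon_K$, and $w(f)$ is the root number of $f$.
\item The Hecke operator $T_r$ is normalized to act on $f$ by $\tilde a_r(f):=r^{1-k/2}a_r(f)$.
\item $K_\infty/K$ is the anticyclotomic $\Z_p$-extension, $\Lambda:=\cO[[\Gal(K_\infty/K)]]$ and $\Psi:G_K\to\Lambda^\times$ is the tautological character. We write $P_0$ for the augmentation ideal and $\breve\Lambda$ for the Iwasawa algebra over the completed maximal unramified extension of $\cO$.
\end{itemize}

\section{Selmer groups}\label{s2}

\subsection{Patched cohomology}

Fix a non-principal ultrafilter on $\mathbb N$. The words ``limit'' and ``almost all $n$'' refer to it. Let $\bG$ be the ultrapower of $G_\Q$. It acts on Galois representations through the limit map $\bG\to G_\Q$. A number field $L$, or a sequence of number fields, defines a subgroup $\bG_L$. An \textbf{ultraprime} is a sequence of primes $\ell=(\ell_n)$ tending to infinity, up to equality for almost all $n$. We choose for it a Frobenius element $\Fr_\ell$ and a generator $\sigma_\ell$ of tame inertia in $\bG$.

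Let $X$ be a finitely generated module over $\cO$ or $\Lambda$, with a continuous action of $G_L$ unramified outside a finite set $S$, and let $\mathfrak m$ be the maximal ideal. If $A$ is a finite set of ultraprimes, the orders of the groups $H^i(G_{L,S\cup A_n},X/\mathfrak m^jX)$ are bounded in $n$. Patched cohomology is the inverse limit over $j$ of their ultraproducts. Both operations are exact on such groups. Hence long exact sequences, Euler characteristic formulas, Poitou--Tate duality and Selmer complexes carry over, with ultraprimes treated as places; see \cite[\S2]{Sw}.

From now on $H^1(L,X)$ is the union over $A$ of the patched groups, and we extend this to localizations of $X$. Its elements are classes of cocycles on $\bG_L$ that are limits of ordinary cocycles.

\subsection{Auxiliary primes}\label{aux}

We use two standard facts. First, the Weil--Deligne representations of $V$ are pure of weight $-1$ at all primes \cite{Ca2,Sa}. Thus $H^1(L,V)=0$ if $L/\Q_r$ is finite and $r\neq p$, while $H^1_e(L,V)=H^1_f(L,V)=H^1_g(L,V)$ if $r=p$. Likewise $H^1_f(\Q_r,\ad)$ equals $H^1(\Q_r,\ad)$ for $r\ne p$ and $H^1_g(\Q_p,\ad)$ for $r=p$.

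Second, either the image of $\rho_f$ is Zariski dense in $\mathrm{GL}_2$, or $f$ has complex multiplication by a field $K_{\rm cm}$ whose discriminant divides $N$. In both cases the image contains an open subgroup of the scalars $\Z_p^\times$ (see \cite{Ri} for the first case). Taking an element of the form $\zeta_0^2\tau\zeta_0^2\tau$, we obtain $\zeta\in G_\Q$ which acts on $V$ as an integer $\alpha>1$ and fixes every ring class field of every imaginary quadratic field.

Fix a finite set $\mathcal K$ of imaginary quadratic fields, containing $K$ and not containing $K_{\rm cm}$. Let $\mathcal F_1$ be the compositum of the field cut out by $\rho_f$ and the ring class fields of $p$-power conductor of the fields in $\mathcal K$. Let $\mathcal F$ be obtained by adjoining all $p$-power roots of the $p$-units of the fields in $\mathcal K$. Let $H\subset\bG$ be the preimage of $G_{\mathcal F}$.

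\begin{definition}
An ultraprime $\ell$ is an \textbf{auxiliary prime} if $\Fr_\ell\in\tau H$.
\end{definition}

In this case $\ell_n$ is inert in every field of $\mathcal K$, and $\ell_n+1$ and $a_{\ell_n}(f)$ tend to $0$. Given $h\in H$ and countably many cocycles, Chebotarev's theorem gives infinitely many auxiliary primes $\ell$ at which the cocycles are unramified and such that they do not distinguish $\Fr_\ell$ from $\tau h$. We then simply write $\Fr_\ell=\tau h$.

For a height one prime $P$ of $\Lambda$, let $W_P$ be $T_f\otimes\Psi$ over the residue field of $P$. Whenever $P=(\varpi)$ is considered, we assume that $\overline\rho_f|_{G_K}$ is absolutely irreducible.

\begin{lemma}\label{res}
Let $W$ be one of the following absolutely irreducible representations of $G_L$:
\begin{enumerate}
\item $W_P$, with $L=K$;
\item a twist of $V$ by a product of the quadratic characters of $\mathcal K$, with $L=\Q$;
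\item an irreducible summand of $\ad(1)$, or one of dimension $\geq2$ of $\ad$, with $L=\Q$.
\end{enumerate}
Then restriction $H^1(L,W)\to\Hom_{\bG_L}(H,W)$ is injective.
\end{lemma}

\begin{proof}
The kernel is $H^1(\mathcal F/L,W)$. The group $\Gal(\mathcal F/\mathcal F_1)$ embeds in a sum of copies of $\Z_p(1)$ and of its twists by the quadratic characters of $\mathcal K$, so it has no non-zero equivariant map to $W$. It remains to show that $H^1(\mathcal F_1/L,W)=0$. This holds as soon as a central element acts by a scalar different from $1$, and $\zeta$ does so with two exceptions.

For $W_{(\varpi)}$, take an element that is non-trivial on $K_\infty$ and trivial on $V$ and on the other ring class towers. It exists because $\epsilon_K$ does not occur in the abelianized Lie algebra of the Galois group of the latter fields. For a summand of $\ad$, the Lie algebra of $\Gal(\mathcal F_1/\Q)$ is reductive and acts on $W$ semisimply without invariants, so its cohomology vanishes.
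\end{proof}

Let $x$ be a cocycle on $\bG_K$ with values in $T_f\otimes\Psi$ or in a specialization of it. Its conjugate $x^\dagger(g):=\tau x(\tau g\tau)$ is a cocycle for $T_f\otimes\Psi^{-1}$. At an auxiliary prime $\ell$ the group $G_{K_\ell}$ acts trivially, and local cohomology has coordinates
$$x_\ru:=x(\Fr_\ell^2),\qquad x_\rs:=x(\sigma_\ell).$$
Up to a unit, the Tate pairing is $[x_\ru,y_\rs]-[x_\rs,y_\ru]$. We have
\begin{equation}\label{local}
x^\dagger_\ru=\tau x_\ru,\qquad x^\dagger_\rs=-\tau x_\rs,\qquad x_\ru=x(h)+\tau x^\dagger(h)\quad\text{if }\Fr_\ell=\tau h .
\end{equation}

\subsection{Bloch--Kato Selmer groups}

Let $W$ be as in Lemma \ref{res}(2). Then $H^1(\Q_\ell,W)$ is a hyperbolic plane. Its only isotropic lines are the unramified line $x_\rs=0$ and the transverse line $x_\ru=0$. For a finite set $A$ of auxiliary primes, let $\Sel(W,A)\subset H^1(\Q,W)$ be defined by the transverse condition at $A$ and the Bloch--Kato conditions elsewhere.

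We say that $\ell$ \textbf{detects} a class $x$ if $x_\rs=0$ and $x_\ru\neq0$. For $\Fr_\ell=\tau h$ this means $(1+\tau)x(h)\neq0$. Finitely many non-zero homomorphisms from $H$ to $E$-vector spaces are simultaneously non-zero on some element. So, by Lemma \ref{res}, one auxiliary prime can detect any finite list of non-zero classes.

\begin{lemma}\label{pm}
Let $\ell\notin A$. The group obtained from $\Sel(W,A)$ by dropping the condition at $\ell$ has one-dimensional image in $H^1(\Q_\ell,W)$. Moreover, $\dim\Sel(W,A\cup\ell)-\dim\Sel(W,A)$ is $-1$ if $\ell$ detects a class of $\Sel(W,A)$, and $+1$ otherwise.
\end{lemma}

\begin{proof}
By global duality the image is its own orthogonal complement. Hence it is the unramified line or the transverse line.
\end{proof}

\subsection{Anticyclotomic Selmer complexes}

Suppose that $p=v\bar v$ splits in $K$, with $v$ induced by $K\subset\overline\Q_p$. For a Galois lattice $T$, let $C(T)$ be the Selmer complex \cite{N3} of $T\otimes\Psi$ with the zero condition at $v$, no condition at $\bar v$, and the unramified condition $R\Gamma(G_w/I_w,T^{I_w}\otimes\Psi)$ at $w\nmid p$. When its cohomology is $\Lambda$-torsion we set
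$$\ch(T):=\prod_i\operatorname{char}_\Lambda\big(H^i(C(T))\big)^{(-1)^i}.$$

We note that $H^0(K_w,W_P)=0$ for $w\mid p$. For $P=(\varpi)$ this holds because $\Psi$ has infinite order on $G_{K_w}$. Otherwise an invariant vector would force the specialization of $\Psi$ to be de Rham at $w$. It would then be an algebraic anticyclotomic Hecke character, hence of weight $0$. But the kernel of monodromy on the Weil--Deligne representation of $V$ has negative weights.

\section{Shimura curves}\label{s3}

\subsection{CM cycles}\label{cm}

Fix a prime $d\geq5$ that does not divide $Np$ and is unramified in the fields of $\mathcal K$. Let $Q$ be a finite set of primes inert in $K$ and prime to $Npd$. Let $B_Q$ be the quaternion algebra whose finite ramified primes are those in $Q$ and those dividing $N^-$, and set $G:=B_Q^\times/\Q^\times$. We fix an Eichler order of level $N^+$ in $B_\emptyset$ containing $\cO_K$. We embed $K$ in $B_Q$ and identify $B_Q$ with $B_\emptyset$ at the finite primes outside $Q$, compatibly with $K$.

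Let $U\subset G(\mathbb A_f)$ be the level given by this order, by the maximal orders at $Q$, and by full level structure at $d$. It is neat. It defines a curve $Y_Q$ over $\Q$ (without cusps) if $\#Q$ is even, and a finite set $Y_Q$ if $\#Q$ is odd. We call $Q$ even or odd accordingly.

Fix a $U_p$-stable $\cO$-lattice $\cV$ in $\operatorname{Sym}^{k-2}\otimes\det^{1-k/2}$. It defines a local system on $Y_Q$. Let $\cD_Q:=\bigoplus_x\cV_x$ be the group of \textbf{cycles}, where $x$ runs over geometric points. For even $Q$, geometric \'etale homology relative to finite sets of points gives an exact sequence of Hecke and Galois modules
$$0\longrightarrow\cH_Q\longrightarrow\mathcal E_Q\overset{\partial}{\longrightarrow}\cD_Q\longrightarrow H_0(Y_Q,\cV),\qquad\cH_Q:=H_1(Y_Q,\cV).$$
We call the elements of $\mathcal E_Q$ \textbf{chains}. Choose a prime $r_0\nmid N$ with $r_0\equiv1\bmod pd$ and set
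$$\vartheta:=(T_{r_0}-r_0-1)\sum_{g\in\PGL_2(\F_d)}g.$$
It acts on $f$ by a non-zero scalar. It kills $H_0(-,\cV/p^j)$ for $Y_Q$ and for all its covers with level at $p$. Hence it kills $H_0(Y_Q,\cV)$ and, by duality, the torsion of $\cH_Q$.

Let $e_0\in\cV$ be a non-zero vector fixed by $K_p^\times$. For $g\in G(\mathbb A_f)$, let $[g]\in\cD_Q\otimes E$ be the CM point (for odd $Q$, the Gross point) defined by $K$ and $g$, together with the vector $g_p^{-1}e_0$. We normalize the Artin map so that $a\in\hat K^\times$ acts by $[g]\mapsto[ag]$. Let $\varsigma_c$ have component $\diag(\ell,1)$ at the primes $\ell\mid c$ and $1$ elsewhere. If $\ell\nmid Npd$ is inert, $\ell\notin Q$ and $g_\ell\in K_\ell^\times$, we have the norm and congruence relations \cite[\S4]{N4}
\begin{equation}\label{ES}
\sum_{i=0}^\ell\sigma_\ell^i[g\varsigma_\ell]=T_\ell[g],\qquad[g\varsigma_\ell]\equiv\Fr_\ell[g]\pmod\ell,
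\end{equation}
the second one for even $Q$.

The newform $f$ gives a map $\psi_f:\cH_\emptyset\to V$. If $\partial b=\vartheta[\varsigma_c]$, the cocycle $g\mapsto\psi_f(gb-b)$ represents $y_c$; see \cite[Ch.~II]{N2} and \cite{IS}. This is up to a fixed non-zero constant, units depending on $c$, Galois conjugation and Atkin--Lehner involutions, none of which affects Theorem \ref{main}.

\subsection{Eigenmaps}

From now on $Q$ is a finite set of auxiliary primes $q$, each with a sign $\epsilon_q$, and $\cD_Q$, $\cH_Q$, $\mathcal E_Q$ denote ultraproducts. A \textbf{limit map} on an ultraproduct of $\cO$-modules $X_n$ is the limit of linear maps $X_n\to T/p^{j_n}T$, where $T$ is a fixed lattice in the target and $j_n\to\infty$.

\begin{definition}
An \textbf{eigenmap} of level $Q$ is a $\bG$-equivariant limit map $\psi:\cH_Q\to V$ if $Q$ is even, and a limit map $\phi:\cD_Q\to E$ if $Q$ is odd, with the following properties. It is invariant under $\PGL_2(\F_d)$. For $q\in Q$, the involution $w_q$ given by a uniformizer of $B_{Q,q}$ acts on it by $\epsilon_q$. For every sequence of primes $r_n\nmid Npd$ outside $Q_n$, the operator $(T_{r_n})$ acts on it by $\lim\tilde a_{r_n}(f)$.
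\end{definition}

Thus $\psi_f$ is a non-zero eigenmap of level $\emptyset$. Let $\psi$ be an eigenmap of even level. The element $\zeta$ fixes all cycles supported on CM points, whatever the CM field. So $\tilde\psi:=(\alpha-1)^{-1}\psi\circ(\zeta-1)$ is a Hecke-equivariant extension of $\psi$ to chains with such a boundary. For a cycle $Z$ supported on CM points we choose $b$ with $\partial b=\vartheta Z$ and set
$$\xi_Z(g):=\tilde\psi(gb)-g\tilde\psi(b),\qquad g\in\bG .$$
This does not depend on $b$, it is Hecke-equivariant in $Z$, and
\begin{equation}\label{cocycle}
\xi_Z(gg')=\xi_{g'Z}(g)+g\xi_Z(g').
\end{equation}
On the stabilizer of $\vartheta Z$ it differs from the Abel--Jacobi cocycle $\psi(gb-b)$ by a coboundary.

\subsection{Level raising: indefinite case}

\begin{proposition}\label{up1}
Let $\psi$ be an eigenmap of even level $Q$ and let $q\notin Q$ have sign $\epsilon$. There is an eigenmap $\phi$ of level $Q\cup q$ such that
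$$\phi(\red Z)=\pr^\epsilon\xi_Z(\Fr_q^2)$$
for every cycle $Z$ supported on CM points with supersingular reduction at $q$. Here $\red[g]=[g]$ if $g_q\in K_q^\times$.
\end{proposition}

\begin{proof}
The supersingular points of $Y_Q$ modulo $q$, with all level structures away from $q$, are identified with $Y_{Q\cup q}$. This is compatible with Hecke operators and CM points, and Frobenius acts as $w_q$; see \cite[\S11]{Ca1} and \cite[\S9]{BD}. For $Z\in\cD_{Q\cup q}$, choose a chain $b$ on the special fibre with $\partial b=\vartheta Z$. Then $(\Fr_q^2-1)b\in\cH_Q$, and we set $\phi(Z):=\pr^\epsilon\psi((\Fr_q^2-1)b)$. This does not depend on $b$, because $\Fr_q^2$ is trivial on $V$. All the required properties are clear.
\end{proof}

The next lemma replaces Ihara's lemma.

\begin{lemma}\label{ihara}
Assume $\psi\neq0$. Given a sign $\epsilon$, an element $h_0\in H$ and finitely many cocycles, one can choose $q$ so that $\Fr_q=\tau h_0^2$ for these cocycles and $\phi\neq0$.
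\end{lemma}

\begin{proof}
Choose finite Galois extensions $L_n/\Q$ such that $\bG_L$ lies in $H$ and kills the given cocycles.

\emph{Step 1.} We find a cycle $Z$ supported on points with CM by fields $K^*_n\neq K_{\rm cm}$, defined modulo $p^{j_n}$ over subfields $L'_n\supset K_n^*$ of ring class fields, and elements $\sigma\in\bG_{K^*}$, $h\in\bG_{LL'}$ with
\begin{equation}\label{step1}
\xi_{\sigma^2Z-Z}(h)\neq0 .
\end{equation}
Fix a prime $r\geq7$ not dividing $Npd$, and inert in $K_{\rm cm}$ if $f$ has complex multiplication. We drop the index $n$. Let $Y'\to Y_Q$ be a Galois cover with level at $p$ that trivializes $\cV/p^j$, and let $Y''$ be obtained from $Y'$ by adding full level $r^2$. Let $\pi_1,\pi_2:Y''\to Y'$ be given by right translation by $1$ and by $\diag(r^2,1)$. They induce the same map on components. Both are invariant under $u:=\diag(4,1)\in\PGL_2(\Z/r^2)$, which preserves each component of $Y''$.

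The operator $(\pi_{2*}-\pi_{1*})\pi_1^*$ is a fixed non-zero multiple of $T_r^2-(r+1)^2$, which does not kill $f$. Moreover $\vartheta$ kills the cokernels of the maps from $H_1(Y',\cV/p^j)$ and from $\cH_Q/p^j$ to $H_1(Y_Q,\cV/p^j)$. Hence there are $e\in\cV/p^j$ and a loop $\delta$ on $Y''$ such that
$$\psi\vartheta(\pi_{2*}-\pi_{1*})(\delta\otimes e)\neq0$$
in the limit. The Abel--Jacobi classes of the cycles $(\pi_2x-\pi_1x)\otimes e$, pushed forward by $\psi\vartheta$, are the fibres of a finite \'etale torsor over $Y''/\langle u\rangle$. The displayed element is its monodromy along $\delta$.

Enlarge $L$ so that all components and all finite Galois modules above are constant over it, and take a large prime $s$ that splits completely in $L$. By Chebotarev's theorem for curves over $\F_s$, there are two points $x\in Y''(\overline\F_s)$ with $\Fr_sx=xu$ whose Frobenius elements in the torsor differ by the monodromy along $\delta$. Let $x$ be one of them whose Frobenius element has non-zero limit.

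The point $\pi_1x$ is rational over $\F_s$. It is not supersingular, because $w_s$ has no fixed point when there is full level structure at $d$. So $x$ is ordinary, and we replace it by its canonical lift. This is a point with CM by a field $K^*$ in which $s$ splits, and it still satisfies $\Fr_sx=xu$. By Shimura reciprocity, the torus of $x$ at $r$ contains an element congruent to $u$ modulo $r^2$. Thus $r$ splits in $K^*$, and by Hensel's lemma we may take this torus to be diagonal. Therefore $\pi_2x=\sigma^2\pi_1x$, where $\sigma$ is the Frobenius of a prime of $K^*$ above $r$. Now \eqref{step1} holds with $Z:=\pi_1x\otimes e$, $L':=K^*(\pi_1x)$ and $h:=\Fr_s$.

\emph{Step 2.} The element $\gamma:=\tau h_0^2$ is non-trivial on $K^*$. So it acts on $L'$ as an involution with $\gamma\sigma=\sigma^{-1}\gamma$. For $Z'$ in the Galois module generated by $Z$, the restriction of $\xi_{Z'}$ to $\bG_{LL'}$ is a homomorphism, and $\xi_{gZ'}(ghg^{-1})=g\xi_{Z'}(h)$. Since
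$$\sigma^2Z-Z=\sigma(1+\epsilon\gamma)\sigma Z-(1+\epsilon\gamma)Z,$$
we may assume, after replacing $Z$ by $\sigma Z$ if necessary, that $\xi_{(1+\epsilon\gamma)Z}$ is non-zero on $\bG_{LL'}$. The span of its values is stable under $\gamma$ and under the commutators of $\bG_{K^*}$. As $K^*\neq K_{\rm cm}$, this span is $V$. For $h\in\bG_{LL'}$, formula \eqref{cocycle} gives
$$\pr^\epsilon\xi_Z((\gamma h)^2)=\pr^\epsilon\xi_Z(\gamma^2)+\pr^\epsilon\xi_{(1+\epsilon\gamma)Z}(h).$$
Hence the left side is non-zero for some $h$. Choose $q$ with Frobenius $\gamma h$ on a large enough sequence of number fields. Then $q$ is inert in $K^*$, so $Z$ has supersingular reduction and $\phi(\red Z)\neq0$.
\end{proof}

\subsection{Level raising: definite case}\label{CD}

Let $Q$ be odd and let $q\notin Q$ have sign $\epsilon$. We recall what the \v Cerednik--Drinfeld uniformization and the Picard--Lefschetz formula say about $Y_{Q\cup q}$; see \cite{BC}, \cite{Raj} and \cite[\S\S5, 8]{BD}. Over $K_q$ this curve has a regular semistable model with rational components. Let $\partial:C_1\to C_0$ be the chain complex of the dual graph with coefficients in $\cV$, and let $\partial^*:C_0\to C_1$ be the coboundary.
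\begin{itemize}
\item We have $C_0=\cD_Q\oplus\cD_Q$, the involution $w_q$ exchanges the factors, and
$\partial\partial^*=\left(\begin{smallmatrix}q+1&-T_q\\-T_q&q+1\end{smallmatrix}\right)$.
If $g_q\in K_q^\times$, the cycle $[g]$ is defined over $K_q$ and specializes to $([g],0)$.
\item The vanishing cycles form a submodule $\cW=\operatorname{coker}(\partial^*)(1)$ of $\cH_{Q\cup q}$, with quotient $\ker\partial$. Frobenius acts as $qw_q$ on $\cW$ and as $w_q$ on the quotient.
\item A chain $b$ whose boundary is a combination of such cycles $[g]$ specializes to an element $\bar b\in C_1$, compatibly with boundaries. We have $(g-1)b\in\cW$ for $g\in G_{K_q}$, and $(\sigma_q-1)b$ is a fixed unit times the class of $\bar b$.
\end{itemize}
In particular, every eigenmap of level $Q\cup q$ sends $\cW$ into $V^{-\epsilon}$.

\begin{proposition}\label{up2}
Let $\phi$ be a non-zero eigenmap of odd level $Q$. There are a non-zero eigenmap $\psi$ of level $Q\cup q$ and $C\in E^\times$ such that $\pr^{-\epsilon}\xi_Z(\sigma_q)=C\phi(Z)$ for every combination $Z$ of cycles $[g]$ with $g_q\in K_q^\times$.
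\end{proposition}

\begin{proof}
Define $\phi'(Z,Z'):=\phi(Z)+\epsilon\phi(Z')$ on $C_0$. It kills the image of $\partial\partial^*$, so $\phi'\partial$ is a limit map on $\cW$. It is non-zero because $\vartheta C_0\subset\partial C_1$. The operator $\Fr_q-w_q$ maps $\cH_{Q\cup q}$ into $\cW$, so we can define $\omega:=\phi'\partial\circ(\Fr_q-w_q)$. Then $\omega=-2\epsilon\phi'\partial$ on $\cW$, and $\omega\circ\Fr_q=-\epsilon\omega$.

Consider the space of $E$-valued limit maps on $\cH_{Q\cup q}$ with the Hecke properties of an eigenmap. By the Eichler--Shimura relation and Chebotarev's theorem, each $g\in\bG$ satisfies on this space the characteristic polynomial of $\rho_f(g)$. By \cite{BLR}, the space is therefore the tensor product of the dual of $V$ with the space of eigenmaps. It contains $\omega$, so $\omega=\pr^{-\epsilon}\psi$ for an eigenmap $\psi$. The formula follows from the description of $(\sigma_q-1)b$.
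\end{proof}

\section{Kolyvagin classes}\label{s4}

\subsection{Construction and local properties}

Let $\chi$ be a finite order character of $\Gal(K_\infty/K)$, with values in $E$. Let $z$ be a fixed linear combination of cycles $[g]$ with $g\in G(\Q_p)$, on which $(\cO_K\otimes\Z_p)^\times$ acts by $\chi^{-1}$. Outside Section \ref{s5} we always take $\chi=1$ and $z=[1]$. For a finite set $m$ of auxiliary primes disjoint from $Q$ we set
$$Z_m:=\sum_a\chi(a)\,a\,D_m(z\varsigma_m),$$
where $a\in\hat K^\times$ runs over fixed representatives of the class group.

Let $\psi$ be an eigenmap of even level $Q$. We have $(\sigma_\ell-1)D_\ell=\ell+1-\sum_i\sigma_\ell^i$, and both $\ell+1$ and $T_\ell$ kill $\psi$ for $\ell\in m$. So \eqref{ES} gives $\xi_{gZ_m}=\chi(g)^{-1}\xi_{Z_m}$ for $g\in\bG_K$. By \eqref{cocycle}, the formula $\kappa_m(g):=\chi(g)\xi_{Z_m}(g)$ defines a \textbf{Kolyvagin class} $\kappa_m\in H^1(K,V\otimes\chi)$. It is unramified at the ultraprimes outside $m\cup Q$.

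To study it at $p$ we use the following result.

\begin{theorem}\label{liu}
Let $L/\Q_p$ be finite and let $T$ be a lattice in a representation of $G_L$. Assume that each $T/p^jT$ is a subquotient of a lattice in a semistable representation, with Hodge--Tate weights in a fixed interval. Then $T[1/p]$ is semistable.
\end{theorem}

\begin{proof}
See \cite[Theorem 1.0.2]{Liu}.
\end{proof}

\begin{proposition}\label{KS}~
\begin{enumerate}
\item At the primes above $p$, the class $\kappa_m$ lies in $H^1_f$.
\item At $\ell\notin m\cup Q$ we have $(\kappa_{m\cup\ell})_\ru=0$ and $(\kappa_{m\cup\ell})_\rs=\tau(\kappa_m)_\ru$.
\item At $q\in Q$, both $(\kappa_m)_\ru$ and $(\kappa_m)_\rs$ lie in $V^{-\epsilon_q}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $w\mid p$. There is a finite extension $L/K_w$, independent of $n$, such that $G_L$ acts on $\vartheta z\varsigma_{m_n}$ through the images of $p$-units of $K$ in $\prod_{\ell\in m}\langle\sigma_\ell\rangle$. By the definition of $\mathcal F$, these images are $p^j$-th powers for almost all $n$. So, if we replace each coefficient $i$ of $D_\ell$ by its least residue modulo $p^j$, the cycle $\vartheta Z_{m_n}$ becomes defined over $L$. Hence $\kappa_m|_{G_L}$ is a limit of images under $\psi$ of Abel--Jacobi classes over $L$.

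These classes are de Rham, since they come from the cohomology of algebraic varieties. This suffices for $Q=\emptyset$. Otherwise $\cH_{Q_n}\otimes\overline\Q_p$ is a sum of representations of newforms of weight $k$ and bounded level at $p$. These have finitely many inertial types, so they all become semistable over a fixed extension of $L$, and so do the de Rham extensions given by our classes. By Theorem \ref{liu}, $\kappa_m$ lies in $H^1_g=H^1_f$.

(2) Write $Z_{m\cup\ell}=D_\ell Z'$, and choose chains with $\partial b_0=\vartheta Z_m$ and $\partial b_1=\vartheta Z'$. A chain is determined by its boundary and by its specialization modulo $\ell$, on which inertia acts trivially. By \eqref{ES} we may assume that $b_1$ and $\Fr_\ell b_0$ have the same specialization. On the special fibre $T_\ell=\Fr_\ell+\ell\Fr_\ell^{-1}$, so in $\cH_Q$ we have
$$\sum_{i=0}^\ell\sigma_\ell^ib_1-T_\ell b_0=\ell\Fr_\ell^{-1}(\Fr_\ell^2-1)b_0 .$$
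Therefore
$$(\kappa_{m\cup\ell})_\rs=\tilde\psi\big((\sigma_\ell-1)D_\ell b_1\big)=-\psi\Big(\sum_i\sigma_\ell^ib_1-T_\ell b_0\Big)=\tau(\kappa_m)_\ru .$$
Also $(\Fr_\ell^2-1)D_\ell b_1=\frac{\ell(\ell+1)}2(\Fr_\ell^2-1)b_1$, which is killed by $\psi$.

(3) By \S\ref{CD}, the restriction of $\kappa_m$ to $G_{K_q}$ has values in $\psi(\cW)$.
\end{proof}

\subsection{Consequences of the reciprocity laws}

Let $Q^\pm$ be the set of primes of $Q$ of sign $\pm$, and set
$$\Sel^+_Q(m):=\Sel(V,m\cup Q^+),\qquad\Sel^-_Q(m):=\Sel(V^K,m\cup Q^-).$$
We view these groups inside the two eigenspaces of $\dagger$ on $H^1(K,V)$. By \eqref{local} and Proposition \ref{KS}, the component $\kappa_m^\eta$ lies in $\Sel_Q^\eta(m)$, and
\begin{equation}\label{fs}
\loc_\ell\kappa_m^\eta\neq0\iff\loc_\ell\kappa_{m\cup\ell}^{-\eta}\neq0\qquad(\ell\notin m\cup Q).
\end{equation}
We call an eigenmap \textbf{non-degenerate} if, for some $m$, we have $\kappa_m\neq0$ (even level) or $\phi(Z_m)\neq0$ (odd level). In the first case there are non-zero components of both signs, by \eqref{fs}. The next lemma is the exchange argument of Kolyvagin and Zhang.

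\begin{lemma}\label{exch}
If $\kappa_m^\eta\neq0$ and $r\in m\cup Q^{-\eta}$, then $\loc_r\kappa_{m\cup\ell}^{-\eta}\neq0$ for some $\ell\notin m\cup Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{pm} there is a non-zero class $x$ satisfying the conditions of $\Sel_Q^{-\eta}(m)$ away from $r$. Let $\ell$ detect $x$ and $\kappa_m^\eta$. The local pairing of $x$ with $\kappa_{m\cup\ell}^{-\eta}$ is non-zero at $\ell$ and zero away from $\ell$ and $r$. By global reciprocity it is non-zero at $r$.
\end{proof}

\begin{proposition}\label{conseq}~
\begin{enumerate}
\item Suppose that an eigenmap of level $Q\cup q$ is obtained from one of level $Q$ by Proposition \ref{up1} or \ref{up2}. If the former is non-degenerate, so is the latter. The converse holds if $Q$ is odd and $\phi(Z_m)\ne0$ for some $m\not\ni q$, and if $Q$ is even and $q$ detects some $\kappa_m^{\epsilon_q}$.
\item If an eigenmap of even level is non-degenerate and $\Sel^+_Q(\emptyset)\oplus\Sel^-_Q(\emptyset)$ has dimension one, then $\kappa_\emptyset\neq0$.
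\item If $N^-=1$ and $\psi_f$ is non-degenerate, then
$(-1)^{\dim\Sel(V,\emptyset)}=w(f)=-(-1)^{\dim\Sel(V^K,\emptyset)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For even $Q$, use $\phi(Z_m)=\pr^{\epsilon_q}\kappa_m(\Fr_q^2)$. For odd $Q$, use $\pr^{-\epsilon_q}\kappa_m(\sigma_q)=C\phi(Z_m)$, together with Lemma \ref{exch} for $r=q$.

(2) Choose $m$ of minimal size with some $\kappa_m^\eta\neq0$, and suppose that $r\in m$. By minimality and \eqref{fs}, every class indexed by a set of this size is locally trivial at that set, and so belongs to $\Sel^+_Q(\emptyset)\oplus\Sel^-_Q(\emptyset)$. Take $\ell$ as in Lemma \ref{exch} and put $m':=(m\cup\ell)\setminus r$. Then $\loc_r\kappa_{m'}^\eta\neq0$, while $\loc_r\kappa_m^\eta=0$. These two classes are linearly independent, a contradiction.

(3) Start from a non-zero $\kappa_m^\eta$. Repeatedly add a prime that detects the current class and a class in each non-zero group $\Sel_\emptyset^\pm(m)$. The current class stays non-zero, and each dimension $i$ becomes $|i-1|$. We thus reach an $m$ with $\kappa_m^\eta\neq0$ and both dimensions at most $1$. One more step gives $\Sel_\emptyset^{-\eta}(m\cup\ell)\neq0$, so $\Sel_\emptyset^{-\eta}(m)=0$. The action of complex conjugation on Heegner cycles \cite[\S\S6, 10]{N1}, which does not involve $p$, gives $\eta=-w(f)(-1)^{\#m}$. We conclude by Lemma \ref{pm}.
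\end{proof}

\section{Proof of Kolyvagin's conjecture: well-chosen fields}\label{s5}

In this section all primes dividing $Np$ split in $K$, and we use the eigenmap $\psi_f$ of level $\emptyset$. Our goal is the following result.

\begin{theorem}\label{split}
Given $f$ and a finite set of primes containing those dividing $2Np$, there is an imaginary quadratic field $K$, in which these primes split, such that $\psi_f$ is non-degenerate for every choice of $\mathcal K\ni K$ and of $d$.
\end{theorem}

\subsection{Derived $p$-adic $L$-functions}

For a modular form $g$ of even weight $k'$ and trivial character, with coefficients in $\cO$, the series
$$\Phi_g:=\sum_{p\nmid n}n^{-k'/2}a_n(g)q^n$$
is a $p$-adic modular form of weight $0$, that is, an integral function on the ordinary locus.

We take $K_p^\times$ diagonal and $U_p$ upper triangular, with the first coordinate line corresponding to the connected part of the $p$-divisible group. Let $n(b):=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)\in G(\Q_p)$ and fix an isomorphism $\mathbf e:\Q_p/\Z_p\to\mu_{p^\infty}$. For $x\in\hat K^\times\varsigma_c$, the point of $[x]$ is a canonical lift. The points of the $[xn(b)]$ are the torsion points of its Serre--Tate disc. Let $t$ be the Serre--Tate coordinate that takes the value $\mathbf e(b)$ at $[xn(b)]$. On this disc
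$$\Phi_g=\int_{\Z_p^\times}t^y\,d\nu_x(y)$$
for an integral measure $\nu_x$. For $x=a\varsigma_c$ we set
$$\cL_g(x):=\Psi(a)\int_{\Z_p^\times}\Psi(\diag(y,1))^{-1}\,d\nu_x(y)\in\breve\Lambda .$$
Summing over the class group, with $c=1$, gives $\cL_g\in\breve\Lambda$. Up to a unit and the involution of $\Lambda$, this is the square root of the $p$-adic $L$-function of \cite{BDP}, as constructed in \cite[\S3]{CH} and \cite{Hs}. The definition also applies if a prime that ramifies in $K$ divides the level exactly. Applying $D_c$ before summing, for $g=f$, gives elements $\cL_c\in\breve\Lambda$.

The next formula is essentially that of \cite{BDP,CH} for $p\nmid N$, of \cite{Cas1} for $p\parallel N$, and of \cite{LZZ} for $k=2$. The general case is short, because our cycles lie in a single residue disc. Let $\log_f$ be the Bloch--Kato logarithm paired with the differential $\omega_f$.

\begin{proposition}\label{BDP}
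Let $\varphi(y)=\sum_b\hat\varphi(b)\mathbf e(by)$ be a locally constant function on $\Z_p$, supported on $\Z_p^\times$. The Abel--Jacobi class of $Z=\sum_b\hat\varphi(b)[xn(b)]$ satisfies
$$\log_f\xi_Z=C\int\varphi\,d\nu_x,$$
where $\nu_x$ is attached to $\Phi_f$ and $C\neq0$ does not depend on $x$ or $\varphi$.
\end{proposition}

\begin{proof}
The logarithm is the difference between two lifts of $Z$ to relative de Rham homology: the lift fixed by Frobenius and killed by monodromy, and a lift in $\mathrm{Fil}^0$. The second pairs trivially with $\omega_f$.

Let $D$ be an overconvergent closed disc, inside the Serre--Tate disc, containing the support of $Z$. The vectors of the $[xn(b)]$ all come from the endomorphism $\sqrt{D_K}$ of the common special fibre. So they are values of one horizontal section $e$ on $D$. As $\sum_b\hat\varphi(b)=\varphi(0)=0$, the cycle $Z$ is the boundary of a unique relative class on $D$. Hyodo--Kato cohomology is functorial for smooth dagger varieties \cite{CN}. Apply this to the Kuga--Sato variety and its restrictions to $D$ and to the support of $Z$. By uniqueness, the class on $D$ is fixed by Frobenius and killed by monodromy, so it maps to the first lift. Hence, up to a constant, $\log_f\xi_Z=\sum_b\hat\varphi(b)\,\mathcal P(\mathbf e(b))$, where $\mathcal P$ is an analytic primitive of $\langle\omega_f,e\rangle$ on $D$.

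Write the $t$-expansion of $f$ as $\int_{\Z_p}t^y\,d\nu'(y)$, so that $d\nu_x=y^{-k/2}d\nu'$ on $\Z_p^\times$. By Katz's description of the Gauss--Manin connection \cite{Ka}, up to a constant depending only on $k$ and $K$,
$$\langle\omega_f,e\rangle=\Big(\int t^y\,d\nu'(y)\Big)(\log t)^{k/2-1}\,\frac{dt}t .$$
The part of $\nu'$ supported on $p^j\Z_p$ contributes to $\mathcal P$ a function of $t^{p^j}$. For large $j$ this is constant on the support of $Z$, so it contributes nothing to the sum. For $y\neq0$, integration by parts gives a primitive of $t^y(\log t)^{k/2-1}dt/t$ whose value at a root of unity $t$ is $\pm(k/2-1)!\,y^{-k/2}t^y$. The formula follows.
\end{proof}

For a finite order character $\chi$, take $\varphi(y)=\chi(\diag(y,1))^{-1}$ on $\Z_p^\times$ and $z=\sum_b\hat\varphi(b)[n(b)]$. Let $\kappa_{m,\chi}$ be the resulting Kolyvagin classes. By Proposition \ref{BDP} and the proof of Proposition \ref{KS}(1), the values $C\cL_{m_n}(\chi)$ converge to $\log_f\kappa_{m,\chi}$. As this holds for every $\chi$, the measures $\cL_{m_n}$ have a limit $\cL_m\in\breve\Lambda$, and $\cL_\emptyset=\cL_f$. The map $\log_f$ is injective on the line $H^1_f(K_v,V\otimes\chi)$. So, after extending scalars,
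\begin{equation}\label{recv}
\loc_v\kappa_{m,\chi}=\cL_m(\chi)\,s_\chi,\qquad\text{with }s_\chi\neq0\text{ independent of }m .
\end{equation}
For $\chi=1$ we have $z=[1]-p^{-1}\sum_{i=0}^{p-1}[n(i/p)]$. This cycle is obtained from $[1]$ by elements of $K_p^\times$ and the Hecke operator at $p$, for which $\psi_f$ is an eigenvector. Hence $\kappa_{m,1}$ is a multiple of $\kappa_m$.

\subsection{An Euler system bound}

\begin{lemma}\label{rank2}
Let $S\subset H^1(K,W_P)$ be a non-zero finite-dimensional subspace. For some $h\in H$ the map $S\to W_P$, $y\mapsto y((\tau h)^2)$, is non-zero. If $\dim S\geq2$ it can be made surjective, unless $P=P_0$ and $S$ lies in an eigenspace of $\dagger$.
\end{lemma}

\begin{proof}
Let $P\neq P_0$. Then $W_P$ is not isomorphic to its conjugate $W_P^\dagger$, as their determinants differ. By Lemma \ref{res} and Schur's lemma, the image of $H$ spans $\Hom(S,W_P)\oplus\Hom(S^\dagger,W_P^\dagger)$. This image is a module over an infinite subring of the residue field: take $\Z$ in characteristic $0$, and $\F_p[\Psi(\gamma)+\Psi(\gamma)^{-1}]$ for $P=(\varpi)$, with $\gamma$ the central element from the proof of Lemma \ref{res}. So it is Zariski dense, and we conclude by \eqref{local}.

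Let $P=P_0$ and let $S^\pm$ be the projections of $S$ to the eigenspaces. In the same way $H$ is Zariski dense in $\Hom(S^+\oplus S^-,V)$. Our map is $y\mapsto(1+\tau)y^+(h)+(1-\tau)y^-(h)$, and the claims follow.
\end{proof}

Below, $\ord_P$ on $\breve\Lambda$ means the order at any chosen prime above $P$.

\begin{theorem}\label{bound}
Assume $\cL_f\neq0$. Then $C(T_f)$ has torsion cohomology and
$$\ord_P\ch(T_f)\leq2\ord_P\cL_f$$
for every $P\neq(\varpi)$, and also for $P=(\varpi)$ if $\overline\rho_f|_{G_K}$ is absolutely irreducible. If equality holds for $P=P_0$, then $\psi_f$ is non-degenerate.
\end{theorem}

\begin{proof}
The form $(a,b):=[a,\tau b]$ on $T_f$ is symmetric. Its isotropic lines are $V^\pm$, and its skew-adjoint endomorphisms are the multiples of $\tau$. By \eqref{local}, the Tate pairing of $x$ and $y^\dagger$ at an auxiliary prime $\ell$ is, up to a unit,
$$\{x,y\}_\ell:=(x_\ru,y_\rs)+(x_\rs,y_\ru).$$
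If $y$ is trivial at $v$, then $y^\dagger$ is trivial at $\bar v$. So in the global reciprocity law for $x$ and $y^\dagger$, the only term above $p$ is $\langle x,y^\dagger\rangle_v$.

\emph{Step 1: the cohomology is torsion.} Choose $\chi\neq1$ of finite order with $\cL_f(\chi)\neq0$. By duality it is enough to show that the specialization of $C(T_f)$ at $\chi$ has no non-zero class $y$ in degree $1$. Pairing $y^\dagger$ with $\kappa_{\emptyset,\chi}$ gives $\langle s_\chi,y^\dagger\rangle_v=0$. Pairing it with $\kappa_{\ell,\chi}$ then gives $[(\kappa_{\emptyset,\chi})_\ru,y_\ru]=0$ at every $\ell$. But $\kappa_{\emptyset,\chi}$ and $y$ are linearly independent, as one sees at $v$. This contradicts Lemma \ref{rank2}.

\emph{Step 2: adding a prime.} We attach a parameter $x_\ell\in\{0,1\}$ to each $\ell\in m$, and we impose at $\ell$ the Lagrangian local condition $y_\ru=x_\ell\tau y_\rs$, together with all of the local $H^0$. Let $C(m)$ be the resulting Selmer complex over $\Lambda_P$. Set
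$$\kappa'_{m,\chi}:=\sum_{m'\subset m}\Big(\prod_{\ell\in m\setminus m'}x_\ell\Big)\kappa_{m',\chi},$$
and define $\cL'_m\in\breve\Lambda$ in the same way. Then \eqref{recv} holds for these elements. By Proposition \ref{KS}(2), at $\ell\notin m$ we have
\begin{equation}\label{mod}
(\kappa'_{m\cup\ell,\chi})_\ru=x_\ell(\kappa'_{m,\chi})_\ru,\qquad(\kappa'_{m\cup\ell,\chi})_\rs=\tau(\kappa'_{m,\chi})_\ru .
\end{equation}
In particular $\kappa'_{m,\chi}$ satisfies the local conditions at $m$.

Let $S(m)\subset H^1(K,W_P)$ be the corresponding Selmer group over the residue field. The local conditions are self-dual with respect to $\dagger$, and $H^0(K_w,W_P)=0$ for $w\mid p$. So $C(m)$ is represented in degrees $1$ and $2$ by a square matrix of size $\dim S(m)$. We call $m$ \emph{good} if this matrix has non-zero determinant and $\cL'_m\neq0$. In that case we set
$$\delta(m):=2\ord_P\cL'_m-\operatorname{length}H^2(C(m)).$$
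The empty set is good by Step 1.

Let $m$ be good, and let $\ell$ detect $\kappa'_{m,\chi}$ for infinitely many $\chi$. We claim that, for a suitable $x_\ell$, the set $m\cup\ell$ is good and $\delta(m\cup\ell)=\delta(m)$.

Let $C^\ell$ be the complex with no condition at $\ell$. There is an exact sequence
$$0\to H^1(C^\ell)\xrightarrow{\ y\mapsto y_\rs\ }T_f\otimes\Lambda_P\to H^2(C(m))\to H^2(C^\ell)\to0 .$$
So $H^1(C^\ell)$ has rank $2$, and on it $y_\ru$ is a linear function of $y_\rs$ over $\operatorname{Frac}\Lambda$. By global reciprocity $\{\ ,\ \}_\ell$ vanishes on $H^1(C^\ell)$. Hence this function is skew-adjoint, that is,
$$y_\ru=\beta\,\tau y_\rs\qquad\text{for some }\beta\in\operatorname{Frac}\Lambda .$$
Choose $x_\ell\neq\beta$. In the analogous sequence for $C(m\cup\ell)$ the first map is $y\mapsto(\beta-x_\ell)\tau y_\rs$. Therefore
$$\operatorname{length}H^2(C(m\cup\ell))=\operatorname{length}H^2(C(m))+2\ord_P(\beta-x_\ell).$$
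A basis of $H^1(C^\ell)$ can be specialized at all but finitely many $\chi$. For such a specialization $y$, formula \eqref{mod} gives
$$\{\kappa'_{m,\chi},y\}_\ell=((\kappa'_{m,\chi})_\ru,y_\rs),\qquad\{\kappa'_{m\cup\ell,\chi},y\}_\ell=(x_\ell-\beta(\chi))\,((\kappa'_{m,\chi})_\ru,y_\rs).$$
For infinitely many $\chi$ the first number is non-zero for some $y$. By global reciprocity and \eqref{recv}, the two numbers are, up to the same unit, $\cL'_m(\chi)\langle s_\chi,y^\dagger\rangle_v$ and $\cL'_{m\cup\ell}(\chi)\langle s_\chi,y^\dagger\rangle_v$. So the identity
$$\cL'_{m\cup\ell}=(x_\ell-\beta)\,\cL'_m$$
holds at infinitely many characters, hence identically. This proves the claim.

\emph{Step 3: killing $S(m)$.} The hypothesis on $\ell$ in Step 2 can be combined with the conclusions of Lemma \ref{rank2}. Indeed, the image of $H$ under all the cocycles involved is a compact group. Lemma \ref{rank2} gives a non-empty open subset of it. Each $\chi$ with $\cL'_m(\chi)\neq0$ gives a dense open subset, namely the complement of the kernel of a non-zero homomorphism to a torsion-free group. These sets intersect, by Baire's theorem.

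Let $m$ be good and let $s:=\dim S(m)\geq2$. The images of $S(m)$ and $S(m\cup\ell)$ at $\ell$ are orthogonal. If $y\mapsto y_\ru$ is surjective on $S(m)$, then $S(m\cup\ell)$ is its kernel and has dimension $s-2$.

If this cannot be arranged, then $P=P_0$ and $S(m)$ lies in the $\eta$-eigenspace for some sign $\eta$. We choose $\ell$ such that $y\mapsto y_\ru$ has image $V^\eta$. Its kernel is non-zero and lies in $S(m\cup\ell)$. By orthogonality every $y\in S(m\cup\ell)$ has $y_\rs\in V^\eta$, whereas classes in the $\eta$-eigenspace have $y_\rs\in V^{-\eta}$. So either $S(m\cup\ell)$ has dimension $s-1$, or it has dimension $s$ and lies in no eigenspace. In the latter case the next step lowers the dimension.

We thus reach a good $m$ with $\delta(m)=\delta(\emptyset)$ and $\dim S(m)\leq1$. Suppose that the dimension is $1$, and let $\ell$ detect $S(m)$. By duality $H^2(C^\ell)=0$, and $H^1(C^\ell)$ is a Lagrangian direct summand of the local cohomology. It meets the unramified Lagrangian in dimension $0$ over the fraction field and in dimension $1$ over the residue field. This is impossible, because the parity of the intersection of two Lagrangians is constant in a family.

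Hence $S(m)=0$, and $\delta(\emptyset)=2\ord_P\cL'_m\geq0$. If $P=P_0$ and $\delta(\emptyset)=0$, then $\cL'_m(1)\neq0$. By \eqref{recv} some $\kappa_{m',1}$ is non-zero, and so is $\kappa_{m'}$.
\end{proof}

\subsection{Main conjectures for a congruent form}

We write $\mu$ and $\lambda$ for the Iwasawa invariants. They are unchanged by the involution of $\Lambda$ and by exchanging $v$ and $\bar v$.

\begin{theorem}\label{Eis}
Let $\theta$ be a primitive Dirichlet character of order and conductor prime to $p$, and let $k'\geq4$ be even. Let $g$ be the Eisenstein series with $a_n(g)=\sum_{ab=n}\theta(a)\theta^{-1}(b)a^{k'-1}$, and set $T_g:=\theta\chi_p^{k'/2}\oplus\theta^{-1}\chi_p^{1-k'/2}$. Assume that $2$, $p$ and the primes dividing the conductor of $\theta$ split in $K$. Then $\mu(\cL_g)=0$, the cohomology of $C(T_g)\otimes^L\F$ is finite, and $\lambda(\ch(T_g))=2\lambda(\cL_g)$.
\end{theorem}

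\begin{proof}
This combines known results, as in \cite[\S\S1--2]{CGLS}. Up to a unit, $\cL_g$ is the anticyclotomic restriction of the Katz $p$-adic $L$-function of one summand of $T_g$ \cite[Proposition 37]{Kr}. By the functional equation, the restriction for the other summand has the same invariants. The vanishing of $\mu$ is \cite[Theorem I]{Hi}.

By the two-variable main conjecture \cite{Ru1,Ru2,JLK}, the Katz function of each summand generates the characteristic ideal of its Selmer complex over the $\Z_p^2$-extension. Indeed, $H^2$ of that complex is pseudo-isomorphic to the classical Iwasawa module. At the prime which is the kernel of the map to $\Lambda/\varpi$, the complex is represented by a square matrix, and its determinant is a unit because $\mu=0$. Restricting to the anticyclotomic line gives the statement.
\end{proof}

\begin{theorem}\label{FW}
Let $g$ be a newform of even weight $k'$, trivial character and level $Mq$ prime to $p$, where $q\nmid M$ is prime. Assume that:
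\begin{itemize}
\item the primes dividing $2pM$ split in $K$, the prime $q$ ramifies in $K$, and $a_q(g)=-q^{k'/2-1}$;
\item $\overline\rho_g|_{G_K}$ is absolutely irreducible;
\item either $g$ is ordinary at $p$, or $\overline\rho_g|_{G_{\Q_p}}$ is absolutely irreducible.
\end{itemize}
Let $X$ be the dual of the Selmer group of $g$ over the $\Z_p^2$-extension of $K$, strict at one prime above $p$ and relaxed at the other. Let $\cL_g^{\rm Gr}$ be the corresponding two-variable Rankin--Selberg $p$-adic $L$-function. Then:
\begin{enumerate}
\item $\mu(\cL_g)=0$;
\item $\ord_{\mathfrak P}\cL_g^{\rm Gr}\leq\operatorname{length}X_{\mathfrak P}$ for every height one prime $\mathfrak P$ that does not come from the cyclotomic Iwasawa algebra;
\item up to the involution, the anticyclotomic restriction of $\cL_g^{\rm Gr}$ and $\cL_g^2$ generate the same ideal of $\breve\Lambda[1/p]$.
\end{enumerate}
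\end{theorem}

\begin{proof}
For (1) see \cite[Theorem B]{Hs}. For (2) see \cite[Theorem 4.41 and Appendix B]{FW}, which extends \cite{CLW}. Part (3) is the comparison of the interpolation formulas; see \cite[\S2]{Cas2}.
\end{proof}

By (1) and (3), the factors of $\cL_g^{\rm Gr}$ excluded in (2) restrict to non-zero constants on the anticyclotomic line. Selmer complexes commute with this restriction. Hence
\begin{equation}\label{lower}
2\lambda(\cL_g)\leq\lambda(\ch(T_g))
\end{equation}
whenever $C(T_g)$ has torsion cohomology.

\subsection{Proof of Theorem \ref{split}}

\emph{Choice of $g$ and $K$.} Suppose that $\overline\rho_f$ is reducible. Its semisimplification is the reduction of some $T_g$ as in Theorem \ref{Eis}, with $\theta$ unramified outside $N$. We take any $K$ in which the given primes split.

Suppose that $\overline\rho_f$ is irreducible. By \cite{Ed}, its twist by some power of $\overline\chi_p$ comes from a newform $g_0$ of level prime to $p$ and weight at most $p+1$, which is ordinary unless $\overline\rho_f|_{G_{\Q_p}}$ is absolutely irreducible. By Carayol's lemma we may take $g_0$ with trivial character; for $p=3$ we allow an extra prime $\equiv2\bmod3$ in the level. The self-dual twists $\overline\rho_{g_0}$ and $\overline\rho_f$ then differ at most by $\overline\chi_p^{(p-1)/2}$. Multiplying by the Hasse invariant and lifting, if necessary, we get $\overline\rho_{g_0}\cong\overline\rho_f$ and we preserve ordinarity.

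Apply Lemma \ref{ihara} to $\psi_{g_0}$ with $\epsilon=-1$. The resulting map $\phi\ne0$ is also an eigenvector for the Hecke operator at $p$. For almost all $n$, the Deligne--Serre lemma and the Jacquet--Langlands correspondence give a newform $g\equiv g_0$ of the same weight $k'$ and of level $Mq$, where $q=q_n$, with $a_q(g)=-q^{k'/2-1}$. It is ordinary if $g_0$ is. Moreover $q\equiv-1\bmod p$, and $\overline\rho_f(\Fr_q)$ has eigenvalues $\pm1$. We take $K$ ramified at $q$ and split at the given primes and at those dividing $M$. As $\overline\rho_f$ is unramified at $q$, it stays absolutely irreducible over $K$. So Theorem \ref{FW} applies to $g$.

\emph{Comparison of invariants.} Let $\Sigma$ be the set of primes other than $p$ and $q$ that divide the level of $f$ or of $g$. They split in $K$. Write the Euler factor of $\sum n^{-k/2}a_n(f)n^{-s}$ at $r\in\Sigma$ as $P_r(r^{-s})^{-1}$. For the two primes $w\mid r$, the elements $P_r(\Psi(\Fr_w))$ have $\mu=0$ and the same $\lambda$. Removing the coefficients of index divisible by $r$ from $\Phi_f$ multiplies $\cL_f$ by one of these elements. Dropping the conditions above $r$ from $C(T_f)$ multiplies $\ch(T_f)$ by both. So these operations, which we denote by a superscript $\Sigma$, preserve the $\mu$-invariants and the difference $2\lambda(\cL_f)-\lambda(\ch(T_f))$. The same holds for $g$.

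In the reducible case $\Phi_g^\Sigma\equiv\Phi_f^\Sigma\bmod\varpi$, so $\cL_g^\Sigma\equiv\cL_f^\Sigma$. The complex $C^\Sigma(T_f)\otimes^L\F$ is an extension of the two summands of $C^\Sigma(T_g)\otimes^L\F$. When such a reduction has finite cohomology, $\lambda(\ch)$ is its Euler characteristic. So Theorem \ref{Eis} gives $\mu(\cL_f)=0$ and $2\lambda(\cL_f)=\lambda(\ch(T_f))$.

In the irreducible case, the Euler polynomials at $q$ are $1-X^2$ for $f$ and $1-X$ for $g$, modulo $\varpi$. Hence $\Phi_g^\Sigma\equiv(1+V_q)\Phi_f^\Sigma$, where $V_q$ is the usual degeneracy operator. On CM points $V_q$ acts through the prime $\mathfrak q$ above $q$, and $\Psi(\mathfrak q)=1$ because $\mathfrak q^2=(q)$. So $\cL_g^\Sigma\equiv2\cL_f^\Sigma$, and $\mu(\cL_f)=0$. By Theorem \ref{bound} for $P=(\varpi)$, the cohomology of $C^\Sigma(T_f)\otimes^L\F$ is finite.

This complex is quasi-isomorphic to $C^\Sigma(T_g)\otimes^L\F$. Indeed, the local conditions differ only at $\mathfrak q$, by the unramified cohomology of the reduction of $T_g/T_g^{I_{\mathfrak q}}$. This vanishes because Frobenius acts there as $-1$. Thus $C(T_g)$ has torsion cohomology, and \eqref{lower} gives $2\lambda(\cL_f)\leq\lambda(\ch(T_f))$.

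In both cases the inequalities of Theorem \ref{bound} for $P\neq(\varpi)$ must all be equalities. Hence $\psi_f$ is non-degenerate. \qed

\section{Proof of Kolyvagin's conjecture: general case}\label{s6}

Let $K$ be arbitrary again. By Theorem \ref{split} we choose $K'$, split at the primes dividing $2NpD_K$, such that $\psi_f$ is non-degenerate for $K'$. Then we choose $K''$, split at the primes dividing $2NpD_KD_{K'}$, such that $\psi_{f^K}$ is non-degenerate for $K''$. We take $\mathcal K=\{K,K',K''\}$, so that $f$ and $f^K$ have the same auxiliary primes.

Let $Q$ be an ordered set of auxiliary primes with signs. We apply Propositions \ref{up1} and \ref{up2} alternately to the three pairs
$$(f,K),\qquad(f,K'),\qquad(f^K,K''),$$
using the signs $\epsilon_q$ for the first two and $-\epsilon_q$ for the third. For odd $Q$ we call the resulting eigenmaps $\phi_1,\phi_2,\phi_3$.

\subsection{Raising the level}

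For $q\in Q$, let $e_q\in\ad$ be a nilpotent endomorphism with image $V^{-\epsilon_q}$. Let $\Sel_Q(\ad)\subset H^1(\Q,\ad)$ be defined by the conditions $x_\ru=0$ and $x_\rs\in Ee_q$ at $q\in Q$, and by the Bloch--Kato conditions elsewhere. Let $\Sel_Q(\ad(1))$ be the dual Selmer group. The condition at $q$ has the same dimension as $H^0(\Q_q,\ad)$, and the contributions of $p$ and $\infty$ to the Greenberg--Wiles formula cancel. So the two groups have the same dimension $a(Q)$.

\begin{lemma}\label{adj}
Assume $a(Q)>0$. Fix a sign, and finitely many non-zero classes as in Lemma \ref{res}(2). For each $i\in\{0,1\}$ there is $h_0\in H$ such that any $q$ of this sign with $\Fr_q=\tau h_0^2$ detects the given classes and satisfies $a(Q\cup q)=a(Q)-i$.
\end{lemma}

\begin{proof}
Take non-zero classes $x\in\Sel_Q(\ad)$ and $y\in\Sel_Q(\ad(1))$. We claim that $(1+\tau)x(h)$ and $\tr(y(h)e_q)$ are non-zero homomorphisms on $H$. If $f$ has no complex multiplication, this is Lemma \ref{res}. Otherwise $\ad$ is the sum of a plane and of the line $\epsilon_{K_{\rm cm}}$, and $e_q$ is orthogonal to neither. This settles the case of $y$. The line contains no non-zero nilpotent element. So if $x$ had values in it, $x$ would be unramified everywhere, hence zero by finiteness of class numbers. Thus $x$ has a non-zero component in the plane, on which $1+\tau\neq0$. The claim follows.

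Suppose that $q$ detects $x$. By global duality, dropping the condition at $q$ does not enlarge $\Sel_Q(\ad(1))$. Hence $\Sel_{Q\cup q}(\ad(1))$ is the kernel of $y'\mapsto\tr(y'_\ru e_q)$ on $\Sel_Q(\ad(1))$. For $i=1$, choose $h_0$ on which all our homomorphisms are non-zero. For $i=0$, replace it by $\zeta h_0\zeta^{-1}h_0^{-\alpha^2}$. This multiplies the values of cocycles for twists of $V$, for $\ad$ and for $\ad(1)$ by $\alpha-\alpha^2$, by $1-\alpha^2$ and by $0$ respectively.
\end{proof}

\begin{proposition}\label{Q}
There is an odd $Q$ with $a(Q)=0$, $\phi_1\neq0$, $\phi_2(Z_\emptyset)\neq0$ and $\phi_3(Z_\emptyset)\neq0$.
\end{proposition}

\begin{proof}
The Selmer groups of the second and third pairs are
$$\Sel(V,Q^+),\quad\Sel(V^{K'},Q^-)\qquad\text{and}\qquad\Sel(V^K,Q^-),\quad\Sel(V^{KK''},Q^+).$$
Let $r_1,r_2,r_3,r_4$ be their dimensions. The Heegner hypothesis gives $w(f^K)=-w(f)$. So for $Q=\emptyset$, Proposition \ref{conseq}(3) gives $r_1\equiv r_4\not\equiv r_2\equiv r_3\bmod2$.

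We add primes one at a time. Each new prime is required to detect a class in each of the four groups that is non-zero. When the current level is even, it is also required to detect a Kolyvagin class of the appropriate sign for the second and third pairs, and it is chosen by Lemma \ref{ihara} for the first pair. Then the first eigenmap stays non-zero, and the other two stay non-degenerate by Proposition \ref{conseq}(1).

A prime of sign $+$ replaces $r_1,r_4$ by $|r_1-1|,|r_4-1|$ and leaves $r_2,r_3$ unchanged. A prime of sign $-$ does the opposite. By the parities above, all four dimensions vanish after a suitable odd number of steps. They vanish again after any even number of further primes of sign $+$. We use these to kill $a(Q)$ by Lemma \ref{adj}: we make one step with $i=0$ if $a(Q)$ is odd, and then $a(Q)$ steps with $i=1$.

Let $q$ be the last prime added. At level $Q\setminus q$, the second and third pairs each have a total Selmer group of dimension one, and $q$ detects it. By Proposition \ref{conseq}(2) it is spanned by $\kappa_\emptyset$. We conclude by Proposition \ref{up1}.
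\end{proof}

\subsection{Lifting to newforms}

Fix $Q$ as in Proposition \ref{Q}, and write $Q_n$ also for the product of its primes. Consider the newforms $g$ of weight $k$, trivial character and level dividing $ND_K^2Q_n$ that are new at each $q\in Q_n$, with $a_q(g)=\epsilon_qq^{k/2-1}$. Let $\TT_n$ be the $\cO$-algebra generated by the $T_r$ with $r\nmid NpdD_KQ_n$ acting on them.

\begin{proposition}\label{lift}
For almost all $n$, one of these newforms, $g_n$, has level $NQ_n$ and coefficients in $\cO$, and there is $e_n\in\TT_n$ which kills all the others, in such a way that:
\begin{itemize}
\item $\tr\rho_{g_n}\to\tr\rho_f$ uniformly, and $a_r(g_n)\to a_r(f)$ for every prime $r\nmid N$;
\item the eigenvalue of $e_n$ on $g_n$ has non-zero limit.
\end{itemize}
\end{proposition}

\begin{proof}
As $\phi_1\neq0$, the eigenvalues of $f$ define homomorphisms $\TT_n\to\cO/\varpi^{j_n}$ with $j_n\to\infty$. Replace $\TT_n$ by the corresponding local factor. Over the field cut out by $\overline\rho_f$, its Galois representations have pro-$p$ image and are ramified at a bounded number of primes. So the image of $G_\Q$ has a bounded number of topological generators. The traces of products of at most three generators generate $\TT_n$. Thus $\TT_n=\cO[[X_1,\dots,X_s]]/J_n$, where $s$ is fixed and the $X_i$ map to $0$ in $\cO/\varpi^{j_n}$.

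We claim that there are $F_1,\dots,F_s\in J_n$ whose Jacobian determinant at $0$ has bounded valuation; compare \cite[\S2]{NT}. If not, a primitive vector of $\cO^s$ is killed by the linear parts of all elements of $J_n$ modulo $\varpi^{j'_n}$, where $j_n\geq j'_n\to\infty$. This gives surjections $\TT_n\to(\cO/\varpi^{j'_n})[\varepsilon]$ with $\varepsilon^2=0$.

Let $\mathcal A_n$ be the image of $\TT_n[G_\Q]$ in the product of the representations $\rho_g$. In the limit we obtain an $E[\varepsilon]$-valued pseudocharacter on the ultraproduct of the $\mathcal A_n$, which deforms $\tr\rho_f$ non-trivially. As $\rho_f$ is absolutely irreducible, it is the trace of a representation $\rho_\varepsilon$ \cite{Ro}. The entries of $\rho_\varepsilon$ are linear combinations of four translates of the trace, so they are limit maps. Hence $\rho_\varepsilon$ defines a non-zero class $x\in H^1(\Q,\ad)$, unramified at the ultraprimes outside $Q$.

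We check that $x\in\Sel_Q(\ad)$. Modulo $p^j$, the image of $\rho_\varepsilon$ is a quotient of $\mathcal A_n$ for almost all $n$. The $\mathcal A_n$ are lattices in representations with bounded weights that become semistable over a fixed extension of $\Q_p$. So $x$ lies in $H^1_g=H^1_f$ at $p$, by Theorem \ref{liu}. At the other constant primes there is no condition, by \S\ref{aux}. At $q\in Q$, the shape of a Steinberg representation gives the following relations in $\mathcal A_n$:
$$(\Fr_q-\epsilon_qq)(\Fr_q-\epsilon_q)=0,\qquad(\Fr_q-\epsilon_qq)(\sigma_q-1)=0 .$$
In the limit they say that $x_\ru=0$ and $x_\rs\in Ee_q$. This contradicts $a(Q)=0$ and proves the claim.

By Hensel's lemma, the $F_i$ have a common zero $(b_1,\dots,b_s)\in\cO^s$ which tends to $0$. Write $F_i=\sum_jG_{ij}(X_j-b_j)$ and set $e_n:=\det(G_{ij})$. This element kills each $X_j-b_j$ in $\TT_n$, and its image in $\cO/\varpi^{j_n}$ has bounded valuation. So $e_n\TT_n$ is free of rank one over $\cO$. The action of $\TT_n$ on it defines $g_n$, and $e_n$ kills every other newform.

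After conjugation $\rho_{g_n}\to\rho_f$. Hence the Weil--Deligne representations at each fixed prime converge; at $p$ this follows from \cite[\S2]{Kis}. So the inertial types agree for almost all $n$. By purity, the monodromy operator is non-zero exactly when the Frobenius eigenvalues have ratio $r^{\pm1}$. This property is therefore both open and closed, and the monodromy operators agree as well. Thus $g_n$ has level $NQ_n$, and $a_r(g_n)\to a_r(f)$ for $r\nmid N$.
\end{proof}

\subsection{Toric periods}

An invariant form on $\cV$ defines a pairing $\langle\ ,\ \rangle$ on $\Hom(\cD_{Q_n},E)$, for which the Hecke operators are self-adjoint. We write $(g,g)$ for the Petersson norm of a newform at its own level, not divided by the volume. We need the explicit form of Waldspurger's formula.

\begin{theorem}\label{wald}
Let $g$ be a newform of weight $k$ on $\Gamma_0(M)$. Let $L$ be an imaginary quadratic field of discriminant prime to $M$, such that the inert part $M^-$ is a square-free product of an odd number of primes. Let $\eta$ be a character of the class group of $L$ with $\eta^2=1$. Let $\varphi$ be the form attached to $g$ on the definite quaternion algebra of discriminant $M^-$, of Eichler level $M^+$, viewed as a functional on cycles as in \S\ref{cm}. Then
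$$\Pi(g,L,\eta):=\frac{\big(\sum_a\eta(a)\varphi([a])\big)^2}{\langle\varphi,\varphi\rangle}=C\,\frac{L(g/L,\eta,k/2)}{(g,g)},$$
where $C\neq0$ depends only on $k$, $L$, $d$ and the norm of $e_0$.
\end{theorem}

\begin{proof}
See \cite[Theorem 1.8]{CST}.
\end{proof}

Let $K'''$ be the imaginary quadratic field of discriminant $D_KD_{K'}D_{K''}$, and let $\eta$ be the genus character $\epsilon_{K'}\circ\mathrm{Norm}$. The primes dividing $NQ_n$ decompose in $K'''$ as they do in $K$. We consider
$$\Pi_1:=\Pi(g_n,K,1),\quad\Pi_2:=\Pi(g_n,K',1),\quad\Pi_3:=\Pi(g_n^K,K'',1),\quad\Pi_4:=\Pi(g_n,K''',\eta),$$
and we scale the corresponding functionals $\varphi_{i,n}$ to have image $\cO$.

\begin{lemma}\label{norm}
The valuations of the $\langle\varphi_{i,n},\varphi_{i,n}\rangle$ are bounded. For $i\leq3$, the eigenmap $\phi_i$ is a non-zero multiple of $\lim\varphi_{i,n}$.
\end{lemma}

\begin{proof}
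Let $X_n$ be the lattice of $\cO$-valued functionals on which the $w_q$ act by the prescribed signs. As $p$ is odd, it is an orthogonal summand of a sum of copies of the dual of $\cV$. So its pairing is perfect up to a bounded power of $\varpi$.

The operator $e_n\vartheta$ preserves $X_n$; for $i=3$ we twist $e_n$ by $T_r\mapsto\epsilon_K(r)T_r$. By Proposition \ref{lift}, the Jacquet--Langlands correspondence and the theory of newforms, it is given by
$$x\longmapsto c_n\,\frac{\langle x,\varphi_{i,n}\rangle}{\langle\varphi_{i,n},\varphi_{i,n}\rangle}\,\varphi_{i,n},\qquad\lim c_n\neq0 .$$
For the first claim, take $x\in X_n$ such that $\langle x,\varphi_{i,n}\rangle$ has bounded valuation. For the second, take $x$ converging to a non-zero multiple of $\phi_i$, and note that $e_n\vartheta$ acts on $\phi_i$ by $\lim c_n$.
\end{proof}

\subsection{End of the proof}

We have $L(g_n/K''',\eta,s)=L(g_n^{K'},s)L(g_n^{KK''},s)$. So the same four central values occur in $\Pi_1\Pi_4$ and in $\Pi_2\Pi_3$. By Theorem \ref{wald} and the Rankin--Selberg formula for the Petersson norm,
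$$\Pi_1\Pi_4=C\,\frac{(g_n^K,g_n^K)}{(g_n,g_n)}\,\Pi_2\Pi_3=C'\prod_{r\mid D_K}\big((r+1)^2-\tilde a_r(g_n)^2\big)\,\Pi_2\Pi_3,$$
where $C,C'\neq0$ do not depend on $n$.

The product over $r$ has non-zero limit, by Proposition \ref{lift} and Deligne's bound for $f$. The valuations of $\Pi_2$ and $\Pi_3$ are bounded, by Proposition \ref{Q} and Lemma \ref{norm}. The valuation of $\Pi_4$ is bounded below by Lemma \ref{norm}, since its numerator is integral. Hence the valuation of $\Pi_1$ is bounded above. By Lemma \ref{norm} again, $\phi_1(Z_\emptyset)\neq0$.

Applying Proposition \ref{conseq}(1) once for each prime of $Q$, we find that $\psi_f$ is non-degenerate for $K$. So $\kappa_m\neq0$ at level $\emptyset$ for some $m$. By Lemma \ref{res} there is $h\in H$ with $\kappa_m(h)\neq0$. Replacing $h$ by $\zeta h\zeta^{-1}h^{-1}$ multiplies this value by $\alpha-1$, so we may assume that $h=(h_n)$ fixes all ring class fields of $K$.

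Let $c_n$ be the product of the primes in $m_n$, and fix $M$. For almost all $n$, the integer $c_n$ is a Kolyvagin integer with $M(c_n)\geq M$, and $h_n$ acts trivially on $A_{f,M}$. Moreover, modulo $\varpi^M$ and up to a unit, the value of $z_{c_n}$ at $h_n$ is a fixed non-zero multiple $x\in T_f$ of $\kappa_m(h)$. Theorem \ref{main} follows, with $s=\#m$ and any $C$ such that $x\notin\varpi^CT_f$. \qed

\end{document}
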